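\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\dv}{div}

\title[Coarsening with random initial data]{Lower bounds on coarsening for the volume preserving Allen-Cahn equation with random initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{coarsening, Allen-Cahn equation, volume preserving mean curvature flow, random initial data}
\subjclass[2020]{Primary 35K57, Secondary 35R60, 53E10, 82C26}

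\begin{document}
\maketitle

\begin{abstract}
We study the volume preserving Allen-Cahn equation on $\R^d$ with stationary random initial data. For a symmetric law it reduces to the Allen-Cahn equation. In every dimension we prove that the solution does not freeze: its energy per unit volume is $O(1/\log t)$. We also prove the lower bound in the $t^{1/2}$ law of Lifshitz, Allen-Cahn and Wagner for the radius of curvature of the interface, the diameter of the domains and the critical radius. This bound holds up to logarithmic factors on a set of times of density one. The proof uses the sign of the discrepancy and a monotonicity formula for the linearized equation.
\end{abstract}

\section{Introduction}
Consider open sets $U_t\subset\R^d$ whose boundaries $M_t$ move with the outer normal velocity
\begin{equation}\label{mcf}
V=\lambda-H,
\end{equation}
where $H$ is the sum of the principal curvatures and $\lambda=\lambda(t)$ is the average of $H$ over $M_t$. This is the volume preserving mean curvature flow. For bounded smooth sets,
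\begin{equation}\label{diss0}
\frac{d}{dt}\mathcal L^d(U_t)=0,\qquad \frac{d}{dt}\mathcal H^{d-1}(M_t)=-\int_{M_t}V^2\,d\mathcal H^{d-1}.
\end{equation}
When $\lambda>0$, a ball shrinks or grows according as its radius is smaller or larger than the critical radius $(d-1)/\lambda$. If the two phases are mixed throughout a very large region, the pattern is observed to coarsen, and its length scales grow like $t^{1/2}$. This law goes back to Lifshitz \cite{lifshitz} and Allen and Cahn \cite{allen-cahn} for $\lambda=0$, and to Wagner \cite{wagner} for dilute droplets. See \cite{bray} for a survey.

Most rigorous results say that coarsening is not too fast. Kohn and Otto \cite{kohn-otto} proved such bounds for Cahn-Hilliard models, and Dai and Pego \cite{dai-pego} for mean-field models. Mugnai and Seis \cite{mugnai-seis} treated \eqref{mcf} in the plane under an assumption on collisions. As is pointed out in \cite{kohn-otto}, a bound in the opposite direction cannot hold for all data. Indeed, equal balls and periodic surfaces of constant mean curvature do not move. One has to show that typical data avoid all such states.

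Conlon \cite{conlon} obtained lower bounds for a mean-field equation under conditions on the initial size distribution. For the Allen-Cahn equation on the line, the motion and annihilation of layers are described in \cite{carr-pego,eckmann-rougemont}. Gallay and Slijep\v{c}evi\'c \cite{gallay} showed for $d\le2$ that solutions spend most of the time near equilibria, but their result does not select the pure phases. Hairer, L\^e and Rosati \cite{hlr} followed random data through the formation of interfaces and their subsequent motion by mean curvature on bounded intervals of the rescaled time. For $d\ge2$, when both phases persist, we know of no result showing even that the energy per unit volume of a random solution tends to zero.

We study this problem for the phase field model of \eqref{mcf} introduced by Golovaty \cite{golovaty}:
\begin{equation}\label{aceps}
\varepsilon\varphi_t=\varepsilon\Delta\varphi-\frac{W'(\varphi)}{\varepsilon}+\lambda\sqrt{2W(\varphi)},\qquad W(s)=\frac{(1-s^2)^2}{2}.
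\end{equation}
The multiplier $\lambda(t)$ keeps the average of $k(\varphi)=\varphi-\varphi^3/3$ constant. Takasao \cite{takasao} proved that on the torus, for $d=2,3$, solutions of \eqref{aceps} subconverge to a weak solution of \eqref{mcf}. He observed that in the variable $r$ given by $\varphi=\tanh(r/\varepsilon)$ the forcing term is just the constant $\lambda$. It vanishes on differentiation in $x$, so Ilmanen's argument \cite{ilmanen} gives $|\nabla r|\le1$. In other words, the discrepancy is non-positive, as in Modica's inequality \cite{modica}. Together with the estimate $\int_0^T\lambda^2\,dt\le C(1+T)$, this yields a monotonicity formula.

We use the same observation, but we also differentiate with respect to the initial data, keeping $\lambda$ fixed. The zeroth order coefficient of the resulting equation is a multiple of the discrepancy, and its sign makes perturbations grow. The following formal computation shows the mechanism. A positive normal variation $u$ of \eqref{mcf} with fixed $\lambda$ solves $u_t=\Delta_{M_t}u+|\II|^2u$, where $\II$ is the second fundamental form. Hence
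\begin{equation}\label{formal}
\frac{d}{dt}\int_{M_t}\log u\,d\mathcal H^{d-1}=\int_{M_t}\big(|\nabla\log u|^2+|\II|^2+HV\log u\big)\,d\mathcal H^{d-1}.
\end{equation}
For random data, $u$ can grow on average only like a power of $t$, because a small shift of the data hardly changes their law. So \eqref{formal} bounds the time integral of the mean of $|\II|^2$ by a power of $\log t$. This controls $\lambda$ and the trace-free part of $\II$, about which \eqref{diss0} says nothing.

The main result is Theorem \ref{main}, with the geometric consequences in Corollary \ref{cor}. It shows in every dimension that the energy per unit volume tends to zero. It also shows that the radius of curvature grows at least like $t^{1/2}$, up to logarithms and for most times. We do not prove the conjectured power law for the energy itself, nor a statement for the limit $\varepsilon\to0$; see Remarks \ref{remopen} and \ref{remeps}.

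Some ideas come from other contexts. That generic solutions of an order preserving flow avoid unstable states is a principle of Hirsch \cite{hirsch}. Taking the logarithm of a positive solution of the linearized equation is the device of Fischer-Colbrie and Schoen \cite{fcs}. The passage from stability to a bound on curvature is modelled on Sternberg and Zumbrun \cite{sz}.

Section 2 contains the assumptions and the main results. In Section 3 we prove the energy estimates, the bound on the growth of perturbations and the phase field version of \eqref{formal}. The main results are deduced in Section 4.

\section{Preliminaries and main results}
By scaling we take $\varepsilon=1$. Let $d\ge1$ and $A\ge2$, and let $r_0$ be a random continuous function on $\R^d$. We make the following assumptions.
\begin{enumerate}
\item For some $a\in(0,A]$, the law of $r_0$ is invariant under translations by $a\Z^d$. Almost surely, $|r_0|\le A$ and $r_0$ is $1$-Lipschitz.
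\item The restrictions of $r_0$ to two sets at distance larger than $A$ are independent.
\item For every closed ball $B$ of radius $R\ge A$, every Borel function $F:C(B)\to[-1,1]$ and every $s\in\R$,
\begin{equation}\label{shift}
\big|\Ex F\big((r_0+s)|_B\big)-\Ex F(r_0|_B)\big|\le A|s|R^d .
\end{equation}
\end{enumerate}

\begin{remark}\label{examples}
Let $\xi_j$, $j\in\Z^d$, be independent and uniformly distributed in a bounded interval $I$. The following data satisfy the assumptions for a suitable $A$.
\begin{enumerate}
\item[(i)] $r_0(x)=\sum_j\xi_j\chi(x-j)$, where $\chi\in C_c^\infty(\R^d)$, $\sum_j\chi(\cdot-j)=1$ and $I$ is short enough. If $I$ is close to $0$, this is a small random perturbation of the unstable state $\varphi=0$.
\item[(ii)] $r_0(x)=\max_j(\xi_j-|x-X_j|)$, where the points $X_j$ are uniformly distributed in the cubes $a(j+[0,1)^d)$, independently of each other and of the $\xi_j$. Then $\{r_0>0\}$ is a union of balls with random centers and radii.
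\end{enumerate}
In both cases $r_0|_B$ depends on at most $CR^d$ of the $\xi_j$, and adding $s$ to these adds $s$ to $r_0|_B$. This gives \eqref{shift}. Assumption (3) cannot be dropped, since a nonconstant periodic equilibrium satisfies (1) and (2).
\end{remark}

We call $f$ a stationary field if $f(x)=F(r_0(x+\cdot))$ for a Borel function $F$. For bounded $f$ we set
\[
\av f:=a^{-d}\int_{[0,a)^d}\Ex f(x)\,dx .
\]
By the ergodic theorem, $\av f$ is almost surely the limit of the averages of $f$ over large cubes. Since $\Ex f$ is periodic, we have $\av{f(\cdot+\eta)}=\av f$ for all $\eta\in\R^d$. For the same reason, $\av{\dv X}=0$ for a stationary vector field $X$ with $X$ and $\nabla X$ uniformly bounded. Thus we can integrate by parts inside $\av{\cdot}$.

Put $m:=\av{k(\tanh r_0)}$ and fix $\omega$ with $0<\omega\le\frac23-|m|$. From now on, $c$ and $C$ denote positive constants that depend only on $d$ and $\omega$. We consider
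\begin{equation}\label{ac}
\left\{
\begin{array}{ll}
\varphi_t=\Delta\varphi-W'(\varphi)+\lambda(t)\sqrt{2W(\varphi)},&(x,t)\in\R^d\times(0,\infty),\\
\varphi(x,0)=\tanh r_0(x),&x\in\R^d,
\end{array}\right.
\end{equation}
where $\lambda$ is deterministic, together with the constraint
\begin{equation}\label{constraint}
\av{k(\varphi(\cdot,t))}=m,\qquad t\ge0.
\end{equation}
Define $r$ by $\varphi=\tanh r$, and set
\begin{gather*}
z:=|\nabla r|^2,\qquad y:=1-z,\qquad w:=(1-\varphi^2)^2,\qquad p:=2(1-\varphi^2)y,\\
\mu:=\frac{|\nabla\varphi|^2}{2}+W(\varphi)=\frac{w(1+z)}{2}.
\end{gather*}
The discrepancy $|\nabla\varphi|^2/2-W(\varphi)$ equals $-wy/2$. Since $\nabla w=-4\varphi w\nabla r$, the operator $Lf:=\Delta f-4\varphi\nabla r\cdot\nabla f$ satisfies
\begin{equation}\label{sym}
wLf=\dv(w\nabla f).
\end{equation}
A direct computation from \eqref{ac} gives
\begin{equation}\label{req}
r_t=\Delta r+2\varphi y+\lambda .
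\end{equation}
As $\nabla\lambda=0$, it follows that
\begin{equation}\label{zeq}
z_t=Lz-2|\nabla^2r|^2+2pz .
\end{equation}

\begin{proposition}\label{exist}
There is a unique $\lambda\in L^\infty_{loc}([0,\infty))$ for which the solution of \eqref{ac} with $|\varphi|<1$ satisfies \eqref{constraint}. It has the following properties.
\begin{enumerate}
\item $0\le y\le1$. In particular $p\ge0$ and $w/2\le\mu\le w$.
\item $\av{wr_t}=0$, $\lambda=-4\av{\mu\varphi}/\av w$ and $|\lambda|\le4$.
\item For $t>0$ the function $\lambda$ is $C^1$, and $r$ is smooth in $x$ and $C^1$ in $t$. For $t\ge1$ we have $|\nabla^2r|+|r_t|\le C$.
\end{enumerate}
If $r_0$ and $-r_0$ have the same law, then $\lambda\equiv0$.
\end{proposition}
\begin{proof}
First let $\lambda\in L^\infty_{loc}$ be arbitrary. Comparison with solutions that are constant in $x$ gives a global solution with $|r|\le A+2t+\int_0^t|\lambda|$. By \eqref{zeq},
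\[
y_t\ge Ly-4(1-\varphi^2)z\,y .
\]
As in \cite[Proposition 3.1]{takasao}, the maximum principle gives $y\ge0$, first for mollified data and then in general. Hence $\nabla r$ and $r_t-\Delta r$ are bounded. By interior parabolic estimates, all spatial derivatives of $r$ have deterministic bounds on compact subintervals of $(0,\infty)$. If $|\lambda|\le4$, these bounds depend only on $d$ and the order of the derivative for $t\ge1$.

By \eqref{req} and an integration by parts,
\[
\frac{d}{dt}\av{k(\varphi)}=\av{wr_t}=4\av{w\varphi z}+2\av{w\varphi y}+\lambda\av w=4\av{\mu\varphi}+\lambda\av w .
\]
So \eqref{constraint} holds if and only if $\lambda$ is a fixed point of the map $\lambda\mapsto-4\av{\mu\varphi}/\av w$, whose values lie in $[-4,4]$. Let $|\lambda_1|,|\lambda_2|\le4$ on $[0,T]$. By Duhamel's formula, the corresponding solutions satisfy
\[
\|\varphi_1(\cdot,t)-\varphi_2(\cdot,t)\|_{W^{1,\infty}}\le C_T\int_0^t(t-\tau)^{-1/2}|\lambda_1-\lambda_2|(\tau)\,d\tau .
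\]
Moreover $\av w\ge\exp(-4A-24T)$. Thus the map is a contraction in an exponentially weighted supremum norm. The formula for $\lambda$ shows that it is continuous for $t>0$, and then that it is $C^1$. The last assertion follows from uniqueness.
\end{proof}

Thus for a symmetric law \eqref{ac} is the usual Allen-Cahn equation. We define
\[
E(t):=\av\mu,\qquad \kappa(t):=\Big(\frac{\av{w(|\nabla^2r|^2+y^2)}}{\av w}\Big)^{1/2}.
\]
Here $E$ is the energy per unit volume. The weight $w$ is concentrated near the interface. If $r$ is the signed distance from the interface, then $y=0$ and $|\nabla^2r|=|\II|$ on the interface. So $\kappa$ is the phase field version of the root mean square curvature. Our main result is the following.

\begin{theorem}\label{main}
Let $d\ge1$ and let $r_0$ satisfy the assumptions (1)--(3). Let $\varphi$ and $\lambda$ solve \eqref{ac} and \eqref{constraint}. Then the following hold for every $T\ge A$, with constants depending only on $d$ and $\omega$.
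\begin{enumerate}
\item[(a)] (No freezing)
\[
\frac{c}{T}\le E(T)\le\frac{C}{\log T}.
\]
\item[(b)] (Decay of the curvature)
\[
\int_1^T\min\{\kappa(t)^2,T^{-2/3}\}\,dt\le C(\log T)^3 .
\]
If $\lambda\equiv0$, the minimum may be replaced by $\kappa(t)^2$.
\item[(c)] (Decay of the multiplier) $|\lambda(t)|\le C\kappa(t)$ for all $t>0$.
\item[(d)] (Optimality of the exponent) $\int_1^\infty\kappa(t)^2\,dt=\infty$. In particular,
\[
\limsup_{t\to\infty}\,t^{1/2}(\log t)\,\kappa(t)=\infty.
\]
\end{enumerate}
\end{theorem}

To state the geometric consequences, we measure the interface by $|\nabla k(\varphi)|\,dx$. By the coarea formula, this is the area of the level sets $\{\varphi=s\}$ integrated with the weight $1-s^2$. Let $\II(x)$ be the second fundamental form of the level set through $x$. Let $S_\rho$ be the set of points $x$ such that the connected component of this level set containing $x$ has diameter at most $\rho$.

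\begin{corollary}\label{cor}
Under the assumptions of Theorem \ref{main} the following hold.
\begin{enumerate}
\item[(a)] As $t\to\infty$, $\varphi(\cdot,t)$ converges in law, for the topology of locally uniform convergence, to the random constant that equals $\pm1$ with probability $\frac12\pm\frac34m$.
\item[(b)] Let $d\ge2$. There is a set $\mathcal T\subset[2,\infty)$ with $\mathcal L^1(\mathcal T\cap[0,T])/T\to1$ such that, for $t\in\mathcal T$ and $\rho=t^{1/2}(\log t)^{-3}$,
\[
|\lambda(t)|+\frac{\av{|\II|\,|\nabla k(\varphi)|}}{\av{|\nabla k(\varphi)|}}\le C\frac{(\log t)^2}{t^{1/2}},
\qquad
\frac{\av{\chi_{S_\rho}|\nabla k(\varphi)|}}{\av{|\nabla k(\varphi)|}}\le\frac{2}{\log t}.
\]
\end{enumerate}
\end{corollary}

\begin{remark}\label{remopen}
For $d=1$, layers at distance $\ell$ interact on a time scale exponential in $\ell$ \cite{carr-pego}, so $1/\log T$ is the expected order of $E(T)$. For $d\ge2$ one expects $E(T)\approx T^{-1/2}$. Suppose that $\kappa\ge cE$, as in the usual hypothesis of self-similarity. Then (b) and the monotonicity of $E$ give $E(T)\le CT^{-1/2}(\log T)^{3/2}$. We do not prove this hypothesis, which would exclude closely spaced and almost flat layers. Note also that $\kappa$ includes the interaction of neighboring layers, so (d) concerns curvature and interaction together.
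\end{remark}

\begin{remark}\label{remeps}
Consider \eqref{aceps} with $\varepsilon\le1$ and initial value $\tanh(r_0/\varepsilon)$. The rescaled data $r_0(\varepsilon\,\cdot)/\varepsilon$ satisfy the assumptions with $A/\varepsilon$ in place of $A$. If $r_0$ takes both signs with positive probability, $\omega$ can be chosen independently of $\varepsilon$. The constants in Theorem \ref{main} do not depend on $A$. Hence the curvature $\kappa^\varepsilon$ in the original units satisfies
\[
\int_{\varepsilon^2}^T\min\{(\kappa^\varepsilon)^2,(\varepsilon T)^{-2/3}\}\,dt\le C\big(\log(T/\varepsilon^2)\big)^3,\qquad T\ge A\varepsilon .
\]
The logarithmic dependence on $\varepsilon$ prevents us from passing to the limit.
\end{remark}

\section{Energy estimates}
In this section $\varphi$ and $\lambda$ are those of Proposition \ref{exist}. Set
\[
D:=\av{wr_t^2},\qquad K:=\av{w|\nabla^2r|^2},\qquad G:=K+\av{wp}+D .
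\]
Note that $E\le\av w\le2E$ and $E\le1$.

\begin{proposition}\label{ident}
For $t>0$ we have
\begin{gather}
\mu_t=\dv(wr_t\nabla r)+wr_t(\lambda-r_t),\qquad \frac{dE}{dt}=-D,\label{energy}\\
\frac{d}{dt}\av{wz}=\av{wpz}-K-\av{wr_t\Delta r},\label{bernstein}\\
\lambda^2+D/E\le C\kappa^2.\label{lamkappa}
\end{gather}
For $t\ge1$ we also have
\begin{equation}\label{lamdot}
|\lambda'|\le C(D/E)^{1/2}.
\end{equation}
\end{proposition}
\begin{proof}
We have $\mu_t=\dv(\varphi_t\nabla\varphi)-\varphi_t(\Delta\varphi-W'(\varphi))$. Since $\varphi_t=\sqrt w\,r_t$ and $\nabla\varphi=\sqrt w\,\nabla r$, equation \eqref{ac} gives the first identity in \eqref{energy}. The second one follows from $\av{wr_t}=0$.

Next, $w_tz=r_t\nabla w\cdot\nabla r$. Integrating by parts, we get
\[
\av{w_tz}=-\tfrac12\av{wz_t}-\av{wr_t\Delta r}.
\]
Thus $\frac d{dt}\av{wz}=\frac12\av{wz_t}-\av{wr_t\Delta r}$, and \eqref{bernstein} follows from \eqref{sym} and \eqref{zeq}.

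Using $\av{wr_t}=0$ and \eqref{req}, we obtain
\[
D+\lambda^2\av w=\av{w(r_t-\lambda)^2}=\av{w(\Delta r+2\varphi y)^2}\le C\kappa^2\av w ,
\]
which proves \eqref{lamkappa}. Finally, by \eqref{energy},
\[
\frac{d}{dt}\av{\mu\varphi}=\av{\mu\varphi_t}-\av{wr_t\nabla r\cdot\nabla\varphi}+\av{\varphi wr_t(\lambda-r_t)} .
\]
For $t\ge1$ the function $r_t$ is bounded. So this expression and $\frac d{dt}\av w$ are bounded in absolute value by $C\av{w|r_t|}\le C(ED)^{1/2}$. Now \eqref{lamdot} follows from Proposition \ref{exist} (2).
\end{proof}

The next proposition shows, at a fixed time, that $G$ controls the multiplier, the curvature and the energy.

\begin{proposition}\label{static}
For $t>0$ the following hold.
\begin{enumerate}
\item $\lambda^2\av{w^{3/2}}\le CG$.
\item If $|\lambda|\le1$, then $\kappa^2E\le CG$.
\item For every $M\ge1$,
\[
E\le C\big(M^{-1}+\exp(2M)\,G^{1/2}+G^{2/3}\big).
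\]
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{req} we have $\lambda^2\le C(r_t^2+|\nabla^2r|^2+y^2)$. We multiply by $w^{3/2}\le w$ and use $w^{3/2}y^2\le wp$. This gives (1).

For (2) we expand the identity $\av{\dv(w\varphi y^2\nabla r)}=0$:
\[
\av{wy^2\big((1-\varphi^2)z-4\varphi^2z+\varphi\Delta r\big)}+2\av{w\varphi y\nabla y\cdot\nabla r}=0 .
\]
Substituting $\Delta r=r_t-\lambda-2\varphi y$, we obtain
\[
\av{wy^2\big(\varphi^2(4z+2y)+\lambda\varphi\big)}=\av{wy^2(1-\varphi^2)z}+\av{wy^2\varphi r_t}+2\av{w\varphi y\nabla y\cdot\nabla r}.
\]
If $|\lambda|\le1$, then
\[
\varphi^2(4z+2y)+\lambda\varphi\ge2\varphi^2-|\varphi|\ge1-\tfrac32(1-\varphi^2).
\]
Since $|\nabla y|\le2|\nabla^2r|$, the Cauchy-Schwarz inequality yields
\[
\av{wy^2}\le C\av{wp}+C\av{wy^2}^{1/2}(D+K)^{1/2}.
\]
Hence $\av{wy^2}\le CG$, and (2) follows.

For (3) we regard $w$ as the function $\cosh^{-4}r$ of $r$, so that
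\[
\exp(-4|r|)\le w\le16\exp(-4|r|).
\]
Put $\sigma:=\int_0^Mw\,dr\le\frac23$. Let $F$ be the odd Lipschitz function with $F'=w-\sigma/M$ on $(-M,M)$ and $F=0$ elsewhere. Then $|F|\le1$. From $\av{\dv(F(r)\nabla r)}=0$ we get
\[
\av{wz\chi_{\{|r|<M\}}}\le\frac1M+\av{|\Delta r|\chi_{\{|r|<M\}}}\le\frac1M+C\exp(2M)K^{1/2}.
\]
On $\{|r|\ge M\}$ we have $w\le C/M$. By Jensen's inequality,
\[
\av{wy}\le\av{w^{3/2}y}^{2/3}\le\av{wp}^{2/3}.
\]
Since $E\le\av{wz}+\av{wy}$, we obtain (3).
\end{proof}

We now perturb the initial data. Keep the function $\lambda$ fixed, and let $\varphi^s=\tanh r^s$ solve \eqref{ac} with $r_0+s$ in place of $r_0$. We do not impose \eqref{constraint} on $\varphi^s$. The solution depends smoothly on $s$ in the supremum norm on bounded time intervals. Define $u:=\partial_sr^s|_{s=0}$. The forcing term in \eqref{req} does not depend on $s$, so
\begin{equation}\label{ueq}
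u_t=Lu+pu,\qquad u(\cdot,0)=1 .
\end{equation}
Since $0\le p\le2$, the maximum principle gives
\begin{equation}\label{ubound}
1\le u\le\exp(2t).
\end{equation}
The assumptions (2) and (3) are used only in the following proposition. It shows that on average $u$ is far below this upper bound.

\begin{proposition}\label{random}
Let $T\ge A$ and $0<t\le T$. Then
\begin{equation}\label{sens}
\av{wu}\le CT^{d+1}
\end{equation}
and
\begin{equation}\label{lower}
2E\ge\av{w^{3/2}}\ge c\,(E^{3/2}+T^{-1}).
\end{equation}
\end{proposition}
\begin{proof}
For a bounded continuous function $g$, let $\Phi_x(g)$ be the value of $k(\varphi(x,t))$ for the solution of \eqref{ac} with initial value $\tanh g$ and the fixed function $\lambda$. Put $\Phi^R_x(g):=\Phi_x(g\circ\pi)$, where $\pi$ is the nearest point projection onto $\overline{B_R(x)}$. Then $\Phi_x^R(g)$ depends only on the restriction of $g$ to this ball.

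The nonlinearity $(1-\varphi^2)(2\varphi+\lambda)$ in \eqref{ac} is $12$-Lipschitz on $[-1,1]$. The heat kernel at time $t$ has mass at most $2d\exp(t-R/\sqrt d)$ outside $B_R(0)$. Hence, by comparison,
\[
|\Phi_x^R(g)-\Phi_x(g)|\le4d\exp(13t-R/\sqrt d).
\]
Set $R_j:=2^jC_0T$ for $j\ge0$. We choose $C_0=C_0(d,\omega)\ge1$ so large that
\begin{equation}\label{local}
|\Phi_x^{R_j}(g)-\Phi_x(g)|\le\frac{\omega}{16}\,4^{-jd}\quad\text{for all }g\text{ and }j .
\end{equation}
We apply \eqref{shift} to each term of the series
\[
\Phi_x=\Phi_x^{R_0}+\sum_{j\ge0}\big(\Phi_x^{R_{j+1}}-\Phi_x^{R_j}\big)
\]
and obtain
\[
|\Ex\Phi_x(r_0+s)-\Ex\Phi_x(r_0)|\le A|s|\Big(R_0^d+\sum_{j\ge0}4^{-jd}R_{j+1}^d\Big)\le CT^{d+1}|s| .
\]
Since $\partial_sk(\varphi^s)|_{s=0}=wu$, dividing by $|s|$ and letting $s\to0$ gives \eqref{sens}.

Next write $f:=k(\varphi(\cdot,t))$. If $|x-x'|>2R_0+A$, then $\Phi_x^{R_0}(r_0)$ and $\Phi_{x'}^{R_0}(r_0)$ are independent. By \eqref{local} and $|k|\le\frac23$, the covariance of $f(x)$ and $f(x')$ is at most $\omega/6$. Take a translate $Q$ of $[0,a)^d$ contained in $\{2R_0+A<|\eta|\le CT\}$. The function $\Ex f$ is periodic with mean $m$, so
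\[
a^{-d}\int_Q\av{|f(\cdot+\eta)-f|^2}\,d\eta\ge2\av{f^2}-2m^2-\frac\omega3 .
\]
We have $\frac23-|k(\varphi)|\le w$, hence $f^2\ge\frac49-\frac43w$. Also $m^2\le\frac49-\frac23\omega$. So the right-hand side is at least $\omega-\frac83\av w$.

To bound the left-hand side, let $k_1(s):=\int_0^s(1-\tau^2)^2\,d\tau$. By the Cauchy-Schwarz inequality, $|k(s)-k(s')|^2\le2|k_1(s)-k_1(s')|$ on $[-1,1]$. Moreover $|\nabla k_1(\varphi)|\le w^{3/2}$. Therefore
\[
\av{|f(\cdot+\eta)-f|^2}\le2|\eta|\av{w^{3/2}}.
\]
Using $\av w\le\av{w^{3/2}}^{2/3}$, we arrive at
\[
\omega\le CT\av{w^{3/2}}+\tfrac83\av{w^{3/2}}^{2/3},
\]
and so $\av{w^{3/2}}\ge c/T$. Together with $2E\ge\av w\ge\av{w^{3/2}}\ge E^{3/2}$, this proves \eqref{lower}.
\end{proof}

We come to the monotonicity formula, which corresponds to \eqref{formal}. Set $\psi:=\log u$, which is non-negative by \eqref{ubound}, and define
\[
S(t):=\av{\mu\psi}-\tfrac12\av{wz}.
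\]

\begin{proposition}\label{mono}
For $t>0$ we have
\begin{equation}\label{mono1}
\frac{dS}{dt}\ge\frac{G}{16}-(d+1)D+\av{wr_t(\lambda-r_t)\psi}.
\end{equation}
Moreover, let $T\ge A$ and $\Lambda:=\log T$. Then for $1\le t\le T$,
\begin{equation}\label{mono2}
|S|\le C\Lambda E,\qquad \frac{dS}{dt}\ge\frac{G}{16}-C\Lambda D-C\Lambda|\lambda|(ED)^{1/2}-CT^{-3}.
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{ueq} we have $\psi_t=L\psi+|\nabla\psi|^2+p$. We use \eqref{sym} and \eqref{energy} and integrate by parts. This gives
\begin{equation}\label{mono3}
\frac{d}{dt}\av{\mu\psi}=\Big\langle w\Big(\frac{1+z}{2}\big(|\nabla\psi|^2+p\big)-X\cdot\nabla\psi+r_t(\lambda-r_t)\psi\Big)\Big\rangle,
\end{equation}
where $X:=\frac12\nabla z+r_t\nabla r$. We have $|X|^2\le z(|\nabla^2r|+|r_t|)^2$ and $z\le1$. Completing the square, we get
\[
\frac{1+z}{2}|\nabla\psi|^2-X\cdot\nabla\psi\ge-\frac{|X|^2}{2(1+z)}\ge-\frac14(|\nabla^2r|+|r_t|)^2\ge-\frac38|\nabla^2r|^2-\frac34r_t^2 .
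\]
Subtracting one half of \eqref{bernstein} from \eqref{mono3}, we obtain
\[
\frac{dS}{dt}\ge\frac18K+\frac12\av{wp}-\frac34D+\frac12\av{wr_t\Delta r}+\av{wr_t(\lambda-r_t)\psi}.
\]
Since $\frac12|r_t\Delta r|\le\frac1{16}|\nabla^2r|^2+d\,r_t^2$, this proves \eqref{mono1}.

Now let $1\le t\le T$. By Proposition \ref{random} we have $\av{wu}/\av w\le CT^{d+2}$. The function $s\mapsto(\log3s)^2$ is concave on $[1,\infty)$, so Jensen's inequality for the weight $w/\av w$ gives
\[
\av{w\psi^2}\le C\Lambda^2E .
\]
Hence $|S|\le C\Lambda E$ and $|\av{wr_t\psi}|\le C\Lambda(ED)^{1/2}$.

It remains to estimate $\av{wr_t^2\psi}$. On $\{u\le T^{2d+8}\}$ we have $\psi\le C\Lambda$. On the complement we have $\psi\le2\sqrt u\le2T^{-d-4}u$, and we use $|r_t|\le C$. By \eqref{sens},
\[
\av{wr_t^2\psi}\le C\Lambda D+CT^{-d-4}\av{wu}\le C\Lambda D+CT^{-3}.
\]
Substituting these bounds in \eqref{mono1} gives \eqref{mono2}.
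\end{proof}

\section{Coarsening}
We integrate \eqref{mono2} with three different integrating factors.

\begin{proof}[Proof of Theorem \ref{main}]
Let $T\ge A$ and $\Lambda=\log T$. Statement (c) is contained in \eqref{lamkappa}, and the lower bound in (a) is contained in \eqref{lower}.

First we prove the upper bound in (a). By \eqref{energy} we have $\int_1^TD\,dt\le1$. Integrating \eqref{mono2} and using $|\lambda|\le4$, we get
\[
\int_1^TG\,dt\le C\Lambda+C\Lambda\int_1^TD^{1/2}\,dt\le C\Lambda T^{1/2}.
\]
So there is $t\in[1,T]$ with $G(t)\le C\Lambda T^{-1/2}$. Since $E\le1$, we may assume $\Lambda\ge20$. Proposition \ref{static} (3) with $M=\Lambda/20$ gives
\[
E(T)\le E(t)\le C\big(\Lambda^{-1}+\Lambda^{1/2}T^{-3/20}+\Lambda^{2/3}T^{-1/3}\big)\le C\Lambda^{-1}.
\]
This proves (a). By \eqref{energy} and \eqref{lamkappa},
\[
C\int_1^T\kappa^2\,dt\ge\int_1^T\frac DE\,dt=\log\frac{E(1)}{E(T)} ,
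\]
which tends to infinity by (a). Since $t^{-1}(\log t)^{-2}$ is integrable at infinity, we obtain (d).

Next we prove (b), starting with the times at which $|\lambda|\le\frac12$. Choose $\zeta\in C_c^\infty((-1,1))$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-\frac12,\frac12]$, and evaluate it at $\lambda(t)$. Then $|\zeta'(\lambda)|\le C|\lambda|$. For $1\le t\le T$ we compute, using \eqref{lamdot}, \eqref{lower} and \eqref{mono2},
\[
\begin{split}
\frac{d}{dt}\frac{\zeta^2S}{E}&=\frac{\zeta^2}{E}\frac{dS}{dt}+\frac{\zeta^2SD}{E^2}+\frac{2\zeta\zeta'\lambda'S}{E}\\
&\ge\frac{\zeta^2G}{16E}-C\Lambda\frac DE-C\Lambda\zeta|\lambda|\Big(\frac DE\Big)^{1/2}-CT^{-2}.
\end{split}
\]
By \eqref{lamkappa} and Proposition \ref{static} (2), we have $\lambda^2\le C\kappa^2\le CG/E$ wherever $\zeta\ne0$. So Young's inequality gives
\[
\frac{d}{dt}\frac{\zeta^2S}{E}\ge c\,\zeta^2\kappa^2-C\Lambda^2\frac DE-CT^{-2}.
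\]
By (a) we have $\int_1^TD/E\,dt\le C\Lambda$, and by \eqref{mono2} we have $|S|/E\le C\Lambda$. Hence
\begin{equation}\label{good}
\int_{\{t\in[1,T]\,:\,|\lambda(t)|\le1/2\}}\kappa^2\,dt\le C\Lambda^3 .
\end{equation}
This proves (b) when $\lambda\equiv0$.

Finally we show that the remaining times are rare. Put $\theta(s):=s^{3/2}+T^{-1}$ and write $\theta=\theta(E(t))$. By Proposition \ref{static} (1) and \eqref{lower}, we have $G\ge c\lambda^2\theta$. Also $|S\theta'(E)|\le C\Lambda\theta$. Therefore
\[
\begin{split}
\frac{d}{dt}\frac S\theta&\ge c\lambda^2-C\Lambda\frac D\theta-C\Lambda|\lambda|\frac{(ED)^{1/2}}{\theta}-CT^{-2}\\
&\ge\frac c2\lambda^2-C\Lambda^2\Big(\frac1\theta+\frac E{\theta^2}\Big)D-CT^{-2}.
\end{split}
\]
The substitution $s=T^{-2/3}\tau$ shows that
\[
\sup_{s>0}\frac{s}{\theta(s)}+\int_0^\infty\frac{ds}{\theta(s)}\le CT^{1/3},\qquad \int_0^\infty\frac{s\,ds}{\theta(s)^2}\le CT^{2/3}.
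\]
Since $D=-dE/dt$, integration over $[1,T]$ yields
\begin{equation}\label{bad}
\int_1^T\lambda^2\,dt\le C\Lambda^2T^{2/3}.
\end{equation}
So the set $\{t\in[1,T]:|\lambda(t)|>\frac12\}$ has measure at most $C\Lambda^2T^{2/3}$. It contributes at most $C\Lambda^2$ to the integral in (b). Together with \eqref{good}, this proves (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Since $|\nabla w|\le4w$, we have $w(x)\le\exp(4|x-x'|)\,w(x')$. Hence, for every ball $B$,
\[
\Ex\sup_Bw(\cdot,t)\le C(B,a)\av w ,
\]
which tends to zero by Theorem \ref{main} (a). As $B$ is connected, with probability tending to one $\varphi(\cdot,t)$ is uniformly close on $B$ either to $1$ or to $-1$. We may assume $B\supset[0,a)^d$. Then \eqref{constraint} and $k(\pm1)=\pm\frac23$ show that the two probabilities tend to $\frac12\pm\frac34m$. This proves (a).

For (b), let $\mathcal T$ be the set of $t\ge2$ such that
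\[
\kappa(t)\le\min\{\tfrac12,\,t^{-1/2}(\log t)^2\}.
\]
For large $T$ and $t\in[T/2,T]\setminus\mathcal T$, the integrand in Theorem \ref{main} (b) is at least $cT^{-1}(\log T)^4$. So $\mathcal L^1([T/2,T]\setminus\mathcal T)\le CT/\log T$, and $\mathcal T$ has density one.

Let $t\in\mathcal T$. The bound for $\lambda$ follows from Theorem \ref{main} (c). We have $|\nabla k(\varphi)|=w|\nabla r|$, and $|\II|\le|\nabla^2r|/|\nabla r|$ where $\nabla r\ne0$. Hence
\begin{equation}\label{geo}
\av{|\nabla k(\varphi)|}\ge\av w-\av{wy}\ge(1-\kappa)\av w\ge\tfrac12\av w,\qquad \av{|\II|\,|\nabla k(\varphi)|}\le\kappa\av w .
\end{equation}
This proves the first inequality in (b).

By Sard's theorem, almost every level set of $\varphi(\cdot,t)$ is a smooth hypersurface. Let $\Gamma$ be a component of such a level set with diameter at most $\rho$. Let $\nu$ be its outer unit normal and let $x_0\in\Gamma$. Then
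\[
(d-1)\mathcal H^{d-1}(\Gamma)=\int_\Gamma H\,(x-x_0)\cdot\nu\,d\mathcal H^{d-1}\le\rho\sqrt{d-1}\int_\Gamma|\II|\,d\mathcal H^{d-1}.
\]
We sum over the components that meet $B_N(0)$ and use the coarea formula. This gives
\[
\int_{B_N(0)\cap S_\rho}|\nabla k(\varphi)|\,dx\le\rho\int_{B_{N+\rho}(0)}|\II|\,|\nabla k(\varphi)|\,dx .
\]
Take expectations, divide by the volume of $B_N(0)$ and let $N\to\infty$. By \eqref{geo} we obtain
\[
\av{\chi_{S_\rho}|\nabla k(\varphi)|}\le2\rho\kappa\av{|\nabla k(\varphi)|}.
\]
Since $\rho\kappa\le1/\log t$, the second inequality follows.
\end{proof}

\end{document}
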